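# Siegel and Picard theorems with fewer divisors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D_1,\dots,D_r$ be ample effective divisors on a projective variety of dimension $n$, with at most $m$ of them through any point. Levin proved that if $r>2mn$, then the complement is hyperbolic and has finitely many integral points. He conjectured that $r>2m$ suffices. We prove the analytic half of this conjecture, in a stronger form. For integral points we lower the bound $2mn$ to less than $m\sqrt{8n}$, and we do the same for Levin's degeneracy theorems for big divisors. We also disprove his conjectured bound for big divisors.

## 1. Introduction

Throughout, $X$ is a geometrically irreducible projective variety of dimension $n\ge1$, possibly singular, over $\mathbb C$ or a number field $k$. The $D_1,\dots,D_r$ are effective Cartier divisors on $X$, and $D=\sum D_i$. **No point of $X$ lies on more than $m$ of the $D_i$.** The $D_i$ may have common components.

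We use the terminology of [L].

- $X\setminus D$ is *quasi-Mordellic* if there is a proper Zariski-closed $Z\subset X$ such that $R\setminus Z$ is finite for every number field $k'\supset k$, every finite set $S$ of places of $k'$ containing the archimedean ones, and every set $R\subset X(k')$ of $(D,S)$-integral points.
- It is *Mordellic* if one can take $Z=\emptyset$.
- It is *quasi-Brody hyperbolic* if one proper Zariski-closed subset contains the images of all nonconstant holomorphic maps $\mathbb C\to X\setminus D$.

### Previous results

The main theorem of Levin [L, Theorems 6.1A and 6.1B] says that if $r>2mn$, then:

(a) if all $D_i$ are big, $X\setminus D$ is quasi-Mordellic and quasi-Brody hyperbolic;

(b) if all $D_i$ are ample, $X\setminus D$ is Mordellic, complete hyperbolic, and hyperbolically embedded in $X$.

He conjectured that $r>2m$ suffices in (b) [L, Conjectures 5.4A(b) and 5.4B(b)]. The example of $2n$ hyperplanes in general position in $\mathbb P^n$ shows that this would be optimal.

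To my knowledge, the bound in (b) has since been improved by only one divisor, unless further hypotheses are imposed. For ample divisors in general position (so $m=n\geq2$), Heier and Levin record the bound $r\ge2n^2$ [HL, Theorem 1.4], which uses an estimate of Autissier [A1]. Better bounds are known in three special situations.

- **Restricted divisor classes.** For hypersurface sections in one projective embedding, $r>2m$ gives hyperbolicity (Eremenko–Sodin [ES], Eremenko [E1]). For ample divisors in general position spanning a subgroup of rank $\rho$ in the Néron–Severi group, $r\ge2n+\rho$ suffices in (b) (Noguchi–Winkelmann [NW]). See [HL] for nef divisors.
- **Proper intersections, in (a) only.** If the $D_i$ have no common components, about $mn$ divisors suffice ([L], [A1]). For ample divisors in general position on a Cohen–Macaulay variety with $n\ge2$, the bound is $r\ge2n$ (Autissier [A2]). These hypotheses do not pass to subvarieties, so these results do not give (b).
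- **Surfaces.** If the $D_i$ have no common components, [L] proves (b) for $r>2m$ when $m$ is even, and for $r>2m+1$ when $m$ is odd.

### New results

**Theorem 1.** *Let $X$ be complex and let all $D_i$ be ample. Suppose that*

$$\text{for any }x,y\in X\text{, some }D_i\text{ contains neither }x\text{ nor }y.\tag{T}$$

*Then $X\setminus D$ is complete hyperbolic and hyperbolically embedded in $X$. In particular, this holds if $r>2m$.*

This proves Conjecture 5.4B(b) of [L]. For hyperplanes in $\mathbb P^n$, condition (T) is Zaidenberg's criterion [Z].

**Theorem 2.** *Suppose that*

$$r>2mn\sqrt{\frac{2}{n+1}}.\tag{1}$$

*This holds, for example, if $r\ge m\sqrt{8n}$.*

*(a) If all $D_i$ are big, then $X\setminus D$ is quasi-Mordellic (over a number field) and quasi-Brody hyperbolic (over $\mathbb C$).*

*(b) If all $D_i$ are ample, then $X\setminus D$ is Mordellic.*

For $n=1$, condition (1) is the sharp bound $r>2m$. For arbitrary ample divisors in general position, the numbers of divisors required compare as follows.

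| $n$ | 3 | 4 | 10 | 100 |
|---|---|---|---|---|
| Previous bound $2n^2$ | 18 | 32 | 200 | 20000 |
| Finiteness (Theorem 2) | 13 | 21 | 86 | 2815 |
| Hyperbolicity (Theorem 1, optimal) | 7 | 9 | 21 | 201 |

We do not reach the conjectured bound $r>2m$ for integral points, and we do not improve Autissier's bound $2n$ under his hypotheses.

For big divisors, Levin conjectured that $r>m+m/n$ suffices in (a). This is false.

**Proposition 3.** *Let $m\ge n\ge1$. There is a smooth projective $X$ of dimension $n$ with $r=2m-n+1$ big, base-point-free effective divisors, at most $m$ through any point, such that $X\setminus D$ contains $\mathbb G_m^n$ as a dense open subset. Hence Conjectures 5.1A,B and 5.3A,B of [L] fail whenever $m>n\ge2$.*

## 2. Proof of Theorem 1

Fix a projective embedding of $X$, and let $|g'|$ be the Fubini–Study norm of the derivative of a holomorphic curve $g$. Write $\mathbb D(z,R)$ for an open disc.

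Call $g:\mathbb C\to X$ *admissible* if, for each $i$, its image is either contained in $D_i$ or disjoint from $D_i$. Put $J(g)=\{i:g(\mathbb C)\subset D_i\}$.

The plan is to find an admissible curve of at most linear growth, as in the theorems of Clunie–Hayman [CH] and Eremenko [E2]. We then pass to a limit of rescaled potentials, following an idea of [ES], and obtain two points that violate (T).

### 2.1. Three classical facts

**Green's theorem** ([Gr]; see also [L, §7.2]). *If every admissible curve is constant, then $X\setminus D$ is complete hyperbolic and hyperbolically embedded in $X$.*

**The Brody–Zalcman lemma** (see [Br]). *Let $g:\mathbb C\to X$ be holomorphic, and suppose $R_k|g'(z_k)|\to\infty$. Then there are affine maps $\alpha_k$, sending discs that exhaust $\mathbb C$ into $\mathbb D(z_k,R_k)$, such that a subsequence of $g\circ\alpha_k$ converges locally uniformly to a nonconstant $h:\mathbb C\to X$ with $|h'|\le1$.*

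By Hurwitz's theorem, if $g$ is admissible then so is $h$, and $J(h)\supset J(g)$.

The third fact is a case of the Denjoy–Carleman–Ahlfors theorem. We recall its proof.

**Lemma 4.** *Let $w_1,w_2,w_3\ge0$ be continuous functions on $\mathbb C$, none identically zero, each harmonic where it is positive. Suppose the sets $\{w_j>0\}$ are disjoint and $w_j=O(|z|^\alpha)$ at infinity. Then $\alpha\ge3/2$.*

*Proof.* Replacing $w_j$ by $\max(w_j-\varepsilon,0)$, we may assume the $w_j$ are locally Lipschitz. They are subharmonic. So on every large circle $|z|=t$ each is positive somewhere, and by disjointness each also vanishes somewhere.

Let $\theta_j(t)$ be the angular measure of $\{w_j>0\}$ on this circle, and let $E_j(t)=\int_{|z|<t}|\nabla w_j|^2$. Wirtinger's inequality gives $\|w_j\|_2\le(\theta_j/\pi)\|\partial_\theta w_j\|_2$ on the circle. With Green's formula, for almost all large $t$,

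$$E_j(t)=\int_0^{2\pi}w_j\,t\,\partial_tw_j\,d\theta\le\frac{\theta_j}{2\pi}\int_0^{2\pi}\big((\partial_\theta w_j)^2+t^2(\partial_tw_j)^2\big)d\theta=\frac{\theta_j}{2\pi}\,tE_j'(t).$$

Since $\sum\theta_j\le2\pi$, we have $\sum2\pi/\theta_j\ge9$. Hence $E_1E_2E_3\ge ct^9$ for some $c>0$. On the other hand, the first equality above gives

$$E_j(t)\log2\le\int_t^{2t}E_j(s)\frac{ds}{s}\le\frac12\int_0^{2\pi}w_j(2te^{i\theta})^2\,d\theta=O(t^{2\alpha}).$$

So $6\alpha\ge9$. ∎

### 2.2. An extremal curve

Assume (T), and suppose that a nonconstant admissible curve exists. By Green's theorem it suffices to reach a contradiction.

Choose such a curve $g$ with $J=J(g)$ of maximal cardinality. By the Brody–Zalcman lemma we may assume $|g'|\le1$. Let $I=\{1,\dots,r\}\setminus J$. Condition (T) implies $\bigcap_iD_i=\emptyset$, so $I\neq\emptyset$.

Replace each $D_i$ by a very ample multiple. Choose a basis $s_{i0},s_{i1},\dots$ of its sections, with $s_{i0}$ defining $D_i$, and put

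$$\lambda_i=\log\sum_j|s_{ij}/s_{i0}|^2:X\to[0,\infty].$$

This function is continuous, and is infinite exactly on $D_i$. Set

$$u_i=\lambda_i\circ g\quad(i\in I),\qquad\lambda=\sum_{i\in I}\lambda_i,\qquad u=\lambda\circ g.$$

The $u_i$ are smooth and nonnegative. The function $\min_{i\in I}\lambda_i$ is finite and continuous on the compact set $\bigcap_{j\in J}D_j$ (which is $X$ if $J=\emptyset$). Therefore

$$\min_{i\in I}u_i\ \text{ is bounded on }\mathbb C.\tag{2}$$

Up to a constant factor, $\Delta u_i$ is the squared norm of $g'$ in the embedding given by $D_i$. The differential of a closed embedding is injective on Zariski tangent spaces, and the unit Zariski tangent vectors of $X$ form a compact set. So there is $C_0>0$ with

$$C_0^{-1}|g'|^2\le\Delta u_i\le C_0|g'|^2\qquad(i\in I).\tag{3}$$

### 2.3. Linear growth

**Claim 1.** *There is $A\ge u(0)$ such that, with $K=\{u\le A\}$ and $d(z)=\operatorname{dist}(z,K)$, we have $d(z)|g'(z)|\le A$ for all $z$.*

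Otherwise, for each large integer $k$ there is a disc $\mathbb D(z_k,R_k)$ on which $u>k$, with $R_k|g'(z_k)|>k$. The Brody–Zalcman lemma then gives a nonconstant admissible $h$ with $J(h)\supset J$ and $\lambda(h(0))=\infty$. So $h(0)\in D_i$ for some $i\in I$, and hence $i\in J(h)$. This contradicts the maximality of $J$ and proves the claim.

Claim 1, the bound $|g'|\le1$ and (3) give a constant $C_1$ with

$$0\le\Delta u_i\le\Delta u\le\frac{C_1}{(1+d)^2}.\tag{4}$$

**Claim 2.** $u(z)=O(1+|z|)$.

The set $\{\lambda\le A\}\subset X$ is compact and lies in the open set $\{\lambda<A+1\}$. Since $g$ is $1$-Lipschitz, there is $\delta\in(0,1)$ such that $u\le A+1$ wherever $d\le\delta$.

Now let $R=d(z_0)>\delta$. On $\mathbb D(z_0,R)$ put

$$\psi(z)=C_1\log(1+R-|z-z_0|).$$

This function vanishes on the boundary, and $\Delta\psi\le-C_1(1+R-|z-z_0|)^{-2}$ as distributions. Since $d(z)\ge R-|z-z_0|$, inequality (4) shows that $u+\psi$ is superharmonic. Let $P$ be the harmonic function on the disc with boundary values $u$. Then

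$$0\le u\le P\le u+\psi.$$

The boundary circle contains a point of $K$. Let $z_1$ lie on the radius to that point, at distance $\delta$ from it. Then $P(z_1)\le A+1+C_1\log2$, and Harnack's inequality gives

$$u(z_0)\le P(z_0)\le\frac{2R}{\delta}\,(A+1+C_1\log2).$$

Since $0\in K$, we have $R\le|z_0|$. This proves Claim 2.

### 2.4. Rescaling

Let $M(t)$ be the mean of $u$ on $|z|=t$. By (3), $u$ is subharmonic and not harmonic, so $M(t)$ increases to infinity. By Claim 2, $M(t)/t^{5/4}\to0$. Choose $R_k\ge k$ maximizing this ratio on $[k,\infty)$. Then $M(tR_k)\le t^{5/4}M(R_k)$ for $t\ge1$. Define

$$v_{i,k}(z)=\frac{u_i(R_kz)}{M(R_k)},\qquad d_k(z)=\frac{d(R_kz)}{R_k}.$$

The Poisson inequality gives $u(z)\le3M(2|z|)$, so

$$0\le\sum_{i\in I}v_{i,k}(z)\le3\max(1,2|z|)^{5/4}.$$

By compactness of locally bounded families of subharmonic functions [Hö, Theorem 4.1.9], we may pass to a subsequence along which $v_{i,k}\to v_i$ in $L^1_{\rm loc}$ and almost everywhere, with $v_i\ge0$ subharmonic. The $d_k$ are $1$-Lipschitz and vanish at $0$, so we may also assume that $d_k\to d_\infty$ locally uniformly. Put

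$$v=\sum_{i\in I}v_i,\qquad K_\infty=\{d_\infty=0\}\ni0.$$

Then $v=O(|z|^{5/4})$ at infinity. By (2),

$$\min_{i\in I}v_i=0\quad\text{almost everywhere.}\tag{5}$$

By (3) there is $C_2$ such that $C_2u_i-u$ is subharmonic for every $i\in I$. This function is at least $-A$ on $K$, so its mean over any disc centred on $K$ is at least $-A$. Each point of $K_\infty$ is a limit of points of $K/R_k$. Dividing by $M(R_k)$ and passing to the limit gives

$$\int_{\mathbb D(z,\rho)}v\ \le\ C_2\int_{\mathbb D(z,\rho)}v_i\qquad(z\in K_\infty,\ \rho>0,\ i\in I).\tag{6}$$

The limit functions have three properties.

**(i) No $v_i$ is identically zero.** The mean of $\sum_iv_{i,k}$ over the annulus $1<|z|<2$ is at least $1$, so the same holds for $v$. Now apply (6) with $z=0$ and $\rho=2$.

**(ii) $v=0$ on $K_\infty$.** Suppose $z\in K_\infty$ and $v(z)>0$. The value of a subharmonic function at a point is the limit of its means over small discs. So (6) gives $v_i(z)>0$ for all $i\in I$.

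By upper semicontinuity, $v_i\le(1+1/r)v_i(z)$ on a small disc centred at $z$, for all $i\in I$. The mean of $v_i$ on this disc is at least $v_i(z)$. Hence $\{v_i=0\}$ occupies at most the fraction $1/(r+1)$ of the disc. So all the $v_i$ are simultaneously positive on a set of positive measure, contradicting (5).

**(iii) Each $v_i$ is harmonic outside $K_\infty$ and continuous on $\mathbb C$.** By (4), we have $0\le\Delta v_{i,k}\le C_1/(M(R_k)d_k^2)$. This tends to zero locally uniformly outside $K_\infty$, which gives harmonicity. Continuity at points of $K_\infty$ follows from (ii), nonnegativity and upper semicontinuity.

### 2.5. The two points

On each component $G$ of $\mathbb C\setminus K_\infty$, each $v_i$ is either positive everywhere or identically zero. Put

$$I(G)=\{i\in I:v_i>0\text{ on }G\}.$$

If $I(G)\ne\emptyset$, then by (ii) and (iii) the function $v\mathbf 1_G$ is nonzero, continuous, and harmonic where it is positive. It is also $O(|z|^{5/4})$. By Lemma 4 there are at most two such components. So by (i) there are components $G_1,G_2$, possibly equal, with $I=I(G_1)\cup I(G_2)$.

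For $l=1,2$ choose $\zeta_l\in G_l$ such that $v_{i,k}(\zeta_l)\to v_i(\zeta_l)$ for all $i\in I$. Let $x_l\in X$ be an accumulation point of the sequence $g(R_k\zeta_l)$. For $i\in I(G_l)$,

$$\lambda_i(g(R_k\zeta_l))=M(R_k)\,v_{i,k}(\zeta_l)\to\infty,$$

so $x_l\in D_i$. Also $x_l\in D_j$ for every $j\in J$. Thus each of $D_1,\dots,D_r$ contains $x_1$ or $x_2$, contradicting (T).

Finally, two points lie on at most $2m$ of the divisors in total, so $r>2m$ implies (T). This proves Theorem 1. ∎

## 3. A lower bound for beta constants

For a big divisor $L$ and a prime divisor $B$ on a smooth projective variety, put

$$\beta(L,B)=\lim_{N\to\infty}\frac{\sum_{j\ge1}h^0(NL-jB)}{N\,h^0(NL)},\qquad\varphi(t)=\frac{\operatorname{vol}(L-tB)}{\operatorname{vol}(L)}.$$

We use standard properties of the volume [La, §2.2]. The function $\varphi$ is continuous and nonincreasing, equals $1$ at $0$, and vanishes for large $t$. It is the pointwise limit of $h^0(NL-\lceil Nt\rceil B)/h^0(NL)$. Hence $\beta(L,B)=\int_0^\infty\varphi$.

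Levin works with a weighted sum of the $D_i$. We work instead with their *maximum* on a suitable blow-up. This lets us bound both the average pole order of a section and the concentration of the vanishing orders. Together these two bounds make $r/m$ enter quadratically.

**Proposition 5.** *Let $X$ be smooth over an algebraically closed field of characteristic $0$. Suppose each $|D_i|$ is base-point free and maps $X$ birationally onto its image. Then there exist:*

- *a birational morphism $\pi:Y\to X$ from a smooth projective variety, which is an isomorphism over $X\setminus D$, such that $\pi^{-1}(D)$ is a simple normal crossings divisor with components $B_1,\dots,B_q$;*
- *a big divisor $L$ on $Y$ with $0\le L\le\pi^*D$;*
- *real numbers $p_i>0$ and $\tau_i\ge0$ with $\sum p_i\le mn$ and $\sum\tau_i=n/(n+1)$;*

*such that, coefficient by coefficient,*

$$\sum_{j=1}^q\beta(L,B_j)\,B_j\ \ge\ L+\sum_{i=1}^r\Big(\frac1{4mp_i}-2\tau_i\Big)\pi^*D_i.\tag{7}$$

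*Proof.* **Step 1: the divisor $L$.** Regard sections as rational functions, and let

$$W=\sum_iH^0(X,D_i)\subset H^0(X,D).$$

Since $1\in W$, the base locus of $W$ lies in $D$. Let $\pi$ be a log resolution of $D$ and of the base ideal of $W$, chosen to be an isomorphism over $X\setminus D$. From now on write $D_i$ for $\pi^*D_i$.

On $Y$, the space $W$ generates an invertible sheaf $\mathcal O(L)$ with $0\le L\le D$. The divisor $L$ is base-point free and big. Since $H^0(X,D_i)$ generates $\mathcal O(D_i)$, every prime divisor $B$ of $Y$ satisfies

$$\operatorname{ord}_BL=\max_i\operatorname{ord}_BD_i.$$

At most $m$ of the numbers $\operatorname{ord}_BD_i$ are nonzero, so $\sum D_i\le mL$. Define

$$p_i=n\,\frac{D_i\cdot L^{n-1}}{L^n}.$$

Both $D_i$ and $L$ are nef and big, so $p_i>0$. Since $L$ is nef and $mL-\sum D_i$ is effective, $\sum p_i\le mn$.

**Step 2: a basis of products.** Let $V_N\subset H^0(Y,NL)$ be the span of all products of $N$ elements of $W$. Since $1\in W$, we have $V_0\subset V_1\subset\cdots$. The function $\nu_N=\dim V_N$ is the Hilbert function of the image of $Y$ under the morphism defined by $W$. This morphism is birational onto its image, so

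$$\nu_N\sim\frac{L^n}{n!}N^n\sim h^0(NL).\tag{8}$$

The space $V_N$ is spanned by products of $N$ functions, each taken from some $H^0(X,D_i)$. Starting from $f_1=1$, successively extend a basis of $V_{N-1}$ to a basis $f_1,\dots,f_{\nu_N}$ of $V_N$ by adding such products. Let $b_{\alpha i}$ be the number of factors of $f_\alpha$ taken from $H^0(X,D_i)$. Then

$$\operatorname{div}f_\alpha\ge-\sum_ib_{\alpha i}D_i,\tag{9}$$

and by (8),

$$\sum_{\alpha\le\nu_N}\sum_ib_{\alpha i}=\sum_{e=1}^Ne(\nu_e-\nu_{e-1})=\Big(\frac n{n+1}+o(1)\Big)N\nu_N.$$

Choose a sequence of integers $N\to\infty$ along which all the limits

$$\tau_i=\lim\frac1{N\nu_N}\sum_{\alpha\le\nu_N}b_{\alpha i}$$

exist. Then $\sum\tau_i=n/(n+1)$.

For the rest of the proof fix $B=B_j$, with its function $\varphi$. Put $c_i=\operatorname{ord}_BD_i$ and $\ell=\operatorname{ord}_BL$. Define

$$Q_-=\int_0^\ell(1-\varphi),\qquad Q_+=\int_\ell^\infty\varphi,$$

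so that $\beta(L,B)-\ell=Q_+-Q_-$.

**Step 3: poles are small on average.** We show that

$$Q_-\le\sum_ic_i\tau_i.\tag{10}$$

Let $\alpha\le\nu_N$. By (9), $f_\alpha\in H^0(NL-eB)$ whenever $e\le N\ell-\sum_ic_ib_{\alpha i}$. So there are at most $\sum_ic_ib_{\alpha i}$ values $e\in\{1,\dots,N\ell\}$ for which $f_\alpha\notin H^0(NL-eB)$. The $f_\alpha$ are linearly independent, and therefore

$$\sum_{e=1}^{N\ell}\big(h^0(NL)-h^0(NL-eB)\big)\le N\ell\,\big(h^0(NL)-\nu_N\big)+\sum_{\alpha\le\nu_N}\sum_ic_ib_{\alpha i}.$$

Divide by $Nh^0(NL)$ and pass to the limit, using (8). This gives (10).

**Step 4: vanishing orders cannot concentrate.** We show that if $c_i>0$, then $\varphi$ is Lipschitz on $[0,\infty)$ with constant $p_i/c_i$. This is a variant of the restriction estimate in [CZ] and [L].

Let $H$ be a general member of $|D_i|$ on $Y$. It is smooth, and $B$ is not one of its components. Let $t\ge0$ and $s>0$ be rational, and let $N$ be sufficiently divisible.

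For every integer $e\ge0$, the sheaf $\mathcal O(NtB+eD_i)$ has a section that vanishes identically on no component of $H$. Multiplication by this section gives

$$h^0(H,NL-NtB-eD_i)\le h^0(H,NL).$$

Apply the restriction sequence to $H$ for $e=0,\dots,Ns-1$. Since $D_i\ge c_iB$, we get

$$\begin{aligned}h^0(NL-NtB)-h^0(NL-N(t+sc_i)B)&\le h^0(NL-NtB)-h^0(NL-NtB-NsD_i)\\&\le Ns\,h^0(H,NL).\end{aligned}$$

As $L$ is nef, $h^0(H,NL)=(D_i\cdot L^{n-1})N^{n-1}/(n-1)!+o(N^{n-1})$. Dividing by $h^0(NL)$ and letting $N\to\infty$ gives $\varphi(t)-\varphi(t+sc_i)\le sp_i$. By continuity this holds for real $s$ and $t$ as well.

**Step 5: conclusion.** By Step 4, $\varphi$ has Lipschitz constant $\Lambda=\min_{c_i>0}p_i/c_i$. At most $m$ of the $c_i$ are nonzero, so

$$\frac1\Lambda=\max_i\frac{c_i}{p_i}\ge\frac1m\sum_i\frac{c_i}{p_i}.$$

Put $y=\varphi(\ell)$. For $t\geq0$ we have $\varphi(\ell+t)\ge y-\Lambda t$, so $Q_+\ge y^2/(2\Lambda)$.

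Similarly, $1-\varphi(\ell-t)\ge1-y-\Lambda t$ for $0\le t\le\ell$. Moreover $(1-y)/\Lambda\le\ell$, because $\varphi(0)=1$. So $Q_-\ge(1-y)^2/(2\Lambda)$.

Adding these bounds gives $Q_++Q_-\ge1/(4\Lambda)$. With (10), we obtain

$$\beta(L,B)-\ell=(Q_++Q_-)-2Q_-\ge\sum_i\Big(\frac1{4mp_i}-2\tau_i\Big)c_i.$$

This is the inequality between the coefficients of $B$ in (7). ∎

## 4. Proof of Theorem 2

We use the General Theorem of Ru and Vojta [RV], which builds on [A2]. The versions with a uniform exceptional set are [RTW, Theorem 3.4] for (A) and [V, Theorem 0.2(b)] for (B). We write $\mathfrak m$ for proximity functions.

**Theorem (Ru–Vojta).** *Let $Y$ be a smooth projective variety, $B_1+\dots+B_q$ a simple normal crossings divisor, $L$ a big divisor, and $\varepsilon>0$. There is a proper Zariski-closed $Z\subset Y$ with the following property.*

*(A) If the data are defined over a number field $k$, then for every finite extension $k'/k$ and every finite set $S$ of places of $k'$,*

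$$\sum_j\beta(L,B_j)\,\mathfrak m_S(B_j,P)\le(1+\varepsilon)h_L(P)+O(1)\qquad(P\in Y(k')\setminus Z).$$

*(B) Over $\mathbb C$, every nonconstant holomorphic $f:\mathbb C\to Y$ with $f(\mathbb C)\not\subset Z$ satisfies*

$$\sum_j\beta(L,B_j)\,\mathfrak m_f(B_j,\rho)\le(1+\varepsilon)T_f(L,\rho)+O(1)$$

*for all $\rho\ge1$ outside a set of finite measure.*

### Proof of (a)

**Reduction.** As in [L, §9], desingularize $X$, replace each $D_i$ by a multiple that defines a birational map, and resolve the base ideals. Then subtract from the pullback of each $D_i$ the fixed part of its linear system.

The new divisors are effective and satisfy the hypotheses of Proposition 5. Each is supported in the preimage of the old $D_i$, so the same $m$ works. Integral points outside a fixed proper closed set lift to the new model, as do entire curves not contained in that set. We may therefore assume that $X$ and the $D_i$ are as in Proposition 5.

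**The exceptional set.** Condition (1) says that $r^2/(4m^2n)>2n/(n+1)$. Fix $\varepsilon>0$ such that

$$\gamma:=\frac{r^2}{4m^2n}-(1+\varepsilon)\Big(\frac{2n}{n+1}+r\varepsilon\Big)>0.$$

Fix an ample divisor $A$. Since the $D_i$ are big and effective, there is an integer $e\ge1$ such that all the divisors $eD_i-D_j$ and $eD_i-A$ are linearly equivalent to effective divisors. Choose such effective divisors, and let $Z_0$ be the union of their supports.

Let $\mathcal A$ be the finite set of integer vectors $a=(a_1,\dots,a_r)$ with $1\le a_i\le2e/\varepsilon+1$. For each $a\in\mathcal A$, apply Proposition 5 to $a_1D_1,\dots,a_rD_r$. Then apply the Ru–Vojta theorem to the resulting $Y$, $L$ and $B_j$, with our $\varepsilon$. Let $Z_a\subset X$ be the image of its exceptional set. In the arithmetic case, we enlarge $k$ so that these finitely many data are defined over it.

Put $Z=Z_0\cup\bigcup_{a\in\mathcal A}Z_a$. This proper closed set depends only on the geometric data.

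**The height inequalities.** We treat both cases together.

- In the arithmetic case, fix a set $R\subset X(k')$ of $(D,S)$-integral points. Write $h_E$ for $h_E(P)$, where $P$ ranges over $R\setminus Z$.
- In the analytic case, suppose that $f:\mathbb C\to X\setminus D$ is nonconstant and $f(\mathbb C)\not\subset Z$. Write $h_E$ for $T_f(E,\rho)$, where $\rho\geq1$ avoids the finitely many exceptional sets of radii given by (B).

The terms $O(1)$ below are independent of $P$ and $\rho$.

The points, or the curve, lift to each model $Y$. There the proximity function of $B_j$ equals $h_{B_j}+O(1)$, because $B_j$ lies over $D$. Also each $h_{B_j}$ is bounded below. So (7) and the Ru–Vojta theorem give, for every $a\in\mathcal A$,

$$h_L+\sum_i\Big(\frac1{4mp_i}-2\tau_i\Big)a_ih_{D_i}\le(1+\varepsilon)h_L+O(1).$$

Here $L$, $p_i$ and $\tau_i$ depend on $a$. Since $0\le L\le\sum a_i\pi^*D_i$, we have $h_L\le\sum a_ih_{D_i}+O(1)$. Therefore

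$$\sum_i\frac{a_ih_{D_i}}{4mp_i}\le\sum_i(2\tau_i+\varepsilon)\,a_ih_{D_i}+O(1)\qquad\text{for all }a\in\mathcal A.\tag{11}$$

As $\mathcal A$ is finite, the $O(1)$ is uniform in $a$.

**Choosing $a$ according to the heights.** Let $\eta=\max_ih_{D_i}$. By the choice of $Z_0$,

$$\eta\le e\,h_{D_i}+O(1)\ \text{ for all }i,\qquad h_A\le e\,\eta+O(1).$$

We claim that $\eta$ is bounded above. Consider a point, or a radius, at which $\eta$ is large enough that $h_{D_i}\ge\eta/(2e)>0$ for all $i$. Put

$$T=\eta/\varepsilon,\qquad a_i=\lceil T/h_{D_i}\rceil.$$

Then $a\in\mathcal A$ and $T\le a_ih_{D_i}\le(1+\varepsilon)T$. By Cauchy–Schwarz, $\sum1/p_i\ge r^2/\sum p_i\ge r^2/(mn)$. So (11) gives

$$\frac{r^2}{4m^2n}\,T\le(1+\varepsilon)\Big(\frac{2n}{n+1}+r\varepsilon\Big)T+O(1).$$

That is, $\gamma T\le O(1)$, which proves the claim.

It follows that $h_A$ is bounded above. In the arithmetic case, Northcott's theorem shows that $R\setminus Z$ is finite. In the analytic case, this contradicts $T_f(A,\rho)\to\infty$. This proves (a).

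### Proof of (b)

Suppose that a set $R$ of integral points is infinite. After extending the field, let $X'$ be a positive-dimensional geometrically irreducible component of its Zariski closure. Then $R\cap X'$ is dense in $X'$, so $X'\not\subset D$.

The $D_i|_{X'}$ are ample effective Cartier divisors, with at most $m$ through any point. The right side of (1) increases with $n$, so (1) holds for $X'$. By (a), $R\cap X'$ is not dense in $X'$, a contradiction. ∎

## 5. Proof of Proposition 3

Put $s=m-n+1$, so that $r=2s+n-1$ and $r-s=m$. Gale's lemma [Ga] provides $2s+n-1$ unit vectors $e_1,\dots,e_r\in\mathbb R^n$ such that, for every $u\ne0$, at least $s$ indices $i$ satisfy $\langle u,e_i\rangle>0$. By compactness there is $\varepsilon>0$ such that, for every unit vector $u$, at least $s$ indices satisfy $\langle u,e_i\rangle\ge\varepsilon$.

For large $N$, let $P_i$ be the convex hull of $0$ and the lattice points within distance $\varepsilon N$ of $Ne_i$. This is an $n$-dimensional lattice polytope. Put

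$$\phi_i(u)=-\min_{x\in P_i}\langle u,x\rangle\ \ge0.$$

If $u$ is a unit vector and $\langle u,e_i\rangle\ge\varepsilon$, then $\phi_i(u)=0$. So for every $u$, at most $r-s=m$ of the numbers $\phi_i(u)$ are positive.

Let $X$ be a smooth projective toric variety whose fan refines the normal fans of all the $P_i$. For each ray $\varrho$, let $u_\varrho$ be its primitive generator and $X_\varrho$ the corresponding boundary divisor. Then

$$D_i=\sum_\varrho\phi_i(u_\varrho)X_\varrho$$

is effective and base-point free, with polytope $P_i$. It is big because $\dim P_i=n$.

Each $\phi_i$ is linear and nonnegative on each cone $\sigma$ of the fan. So the orbit of $\sigma$ meets $D_i$ exactly when $\phi_i$ is positive on the relative interior of $\sigma$. Hence at most $m$ of the $D_i$ pass through any point.

The complement $X\setminus D$ contains the torus $\mathbb G_m^n$. It therefore has a Zariski-dense entire curve, and a Zariski-dense set of integral points whenever the group of $S$-units is infinite. Finally,

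$$(2m-n+1)-\Big(m+\frac mn\Big)=(m-n)\Big(1-\frac1n\Big),$$

which is positive for $m>n\ge2$. ∎

## References

[A1] P. Autissier, *Géométrie, points entiers et courbes entières*, Ann. Sci. Éc. Norm. Supér. 42 (2009), 221–239.

[A2] P. Autissier, *Sur la non-densité des points entiers*, Duke Math. J. 158 (2011), 13–27.

[Br] R. Brody, *Compact manifolds and hyperbolicity*, Trans. Amer. Math. Soc. 235 (1978), 213–219.

[CH] J. Clunie and W. K. Hayman, *The spherical derivative of integral and meromorphic functions*, Comment. Math. Helv. 40 (1966), 117–148.

[CZ] P. Corvaja and U. Zannier, *On integral points on surfaces*, Ann. of Math. 160 (2004), 705–726.

[E1] A. Eremenko, *A Picard type theorem for holomorphic curves*, Period. Math. Hungar. 38 (1999), 39–42.

[E2] A. Eremenko, *Brody curves omitting hyperplanes*, Ann. Acad. Sci. Fenn. Math. 35 (2010), 565–570.

[ES] A. Eremenko and M. Sodin, *The value distribution of meromorphic functions and meromorphic curves from the point of view of potential theory*, St. Petersburg Math. J. 3 (1992), 109–136.

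[Ga] D. Gale, *Neighboring vertices on a convex polyhedron*, in Linear Inequalities and Related Systems, Ann. of Math. Studies 38 (1956), 255–263.

[Gr] M. Green, *The hyperbolicity of the complement of $2n+1$ hyperplanes in general position in $P_n$, and related results*, Proc. Amer. Math. Soc. 66 (1977), 109–113.

[HL] G. Heier and A. Levin, *On the degeneracy of integral points and entire curves in the complement of nef effective divisors*, arXiv:1907.00896.

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.

[L] A. Levin, *Generalizations of Siegel's and Picard's theorems*, Ann. of Math. 170 (2009), 609–655; arXiv:math/0503699. Our numbering follows the arXiv version.

[La] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.

[NW] J. Noguchi and J. Winkelmann, *Nevanlinna Theory in Several Complex Variables and Diophantine Approximation*, Springer, 2014.

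[RTW] E. Rousseau, A. Turchet and J. T.-Y. Wang, *Divisibility of polynomials and degeneracy of integral points*, arXiv:2106.11337.

[RV] M. Ru and P. Vojta, *A birational Nevanlinna constant and its consequences*, Amer. J. Math. 142 (2020), 957–991.

[V] P. Vojta, *Birational Nevanlinna constants, beta constants, and diophantine approximation to closed subschemes*, arXiv:2008.00405.

[Z] M. Zaidenberg, *On hyperbolic embedding of complements of divisors and the limiting behavior of the Kobayashi–Royden metric*, Math. USSR-Sb. 55 (1986), 55–70.
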